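\documentclass[11pt]{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=1.0in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\theoremstyle{definition}
\newtheorem*{nota}{Notation}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\def\pr{\partial}
\def\ve{\varepsilon}
\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\hl{\hat\lambda}
\def\Cu{\mathcal{C}^u}
\def\Cs{\mathcal{C}^s}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Continuous loss of regularity for the 2D Euler equations\\ with vorticity in the critical Sobolev space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a solution of the $2D$ Euler equation whose vorticity is initially in $L^\infty\cap H^1$ and, at every time $0<t\le1$, lies outside $W^{1,p}$ for all $p\ge 2-ct$. This rate is optimal up to the value of $c$, and the result proves a conjecture of Elgindi and Jeong. The main observation is that a strain which reverses twice can arrange vorticity that is small in $H^1$ into a prescribed bounded pattern, and that such patterns can generate a stronger strain of the same kind.
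\end{abstract}

\section{Introduction and the Main Statement}

We study the $2D$ Euler equation for a mean-zero vorticity on the torus $\T^2=[-1,1)^2$:
\begin{equation}\label{eq:Euler}
\pr_t\omega+u\cdot\nabla\omega=0,\qquad u=\nabla^\perp\Delta^{-1}\omega .
\end{equation}
Bounded data give rise to a unique global solution, transported by a H\"older continuous flow. Among uniformly bounded data, the solution in $L^2$ and the flow in $C^0$ depend continuously on the datum in $L^2$, locally uniformly in time \cite{Y,MP}.

Regularity in $H^s$ persists when $s>1$. Bourgain and Li \cite{BL} proved that it fails to persist in the critical space $H^1$. Elgindi and Jeong \cite{EJ} gave a short proof, with explicit data in $L^\infty\cap H^1$ whose solution is not in $L^\infty([0,t_0];H^1)$ for any $t_0>0$. They also showed \cite[Lemma 3]{EJ} that, for every $\omega_0\in L^\infty\cap H^1$,
\begin{equation}\label{eq:losing}
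\omega(t)\in W^{1,p}(\T^2)\qquad\mbox{for}\quad 1\le p\le \frac{2}{1+Ct\|\omega_0\|_{L^\infty}},
\end{equation}
and they conjectured \cite[Conjecture 1]{EJ} that some solutions do lose regularity continuously in this way. We prove the conjecture. Our first result says that small $H^1$ data can become large in a space strictly below the critical one.

\begin{theorem}\label{thm:growth}
There is an absolute constant $c>0$ with the following property. For any $\epsilon>0$ and $0<T\le1/2$, there is a mean-zero $\omega_0\in C^\infty(\T^2)$ such that
\[
\|\omega_0\|_{L^\infty}\le1,\quad \|\omega_0\|_{H^1}<\epsilon,\quad \supp\omega_0\subset B_0(\epsilon),\qquad\mbox{and}\qquad \inf_{T\le t\le 2T}\|\omega(t)\|_{W^{1,2-cT}}>\epsilon^{-1}.
\]
\end{theorem}

The second result is the main one. It gives a single solution which loses regularity at every positive time up to $1$.

\begin{theorem}\label{thm:loss}
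There is an absolute constant $c>0$ with the following property. For any $\epsilon>0$ there is a mean-zero $\omega_0\in L^\infty(\T^2)\cap H^1(\T^2)$, smooth away from the origin and supported in $B_0(\epsilon)$, with $\|\omega_0\|_{L^\infty}\le 1$ and $\|\omega_0\|_{H^1}<\epsilon$, such that for every $0<t\le1$,
\[
\omega(t)\notin W^{s,p}(\T^2)\qquad\mbox{whenever}\quad 0<s\le1,\quad 1\le p<\infty,\quad sp\ge 2-ct .
\]
\end{theorem}

Together with \eqref{eq:losing}, this shows that $p(t)=\sup\{p:\omega(t)\in W^{1,p}\}$ satisfies $ct\le 2-p(t)\le Ct$ for small $t$. The solution also leaves $H^{1-ct/2}$, and every critical space $W^{2/p,p}$ with $2\le p<\infty$.

The closest earlier result is due to Jeong \cite{J}. He obtained continuous loss for bounded data which lie in $W^{1,p}$ only for $p<p_0$, with $p_0<2$ close to $2$, and he left the case of $H^1$ open. Loss of regularity from supercritical data, outside the Yudovich class or in three dimensions, was proved in \cite{CMO,JMO}. Further ill-posedness results at critical regularity are in \cite{JK,JoK,SK1,SK2}. To our knowledge, no solution with $L^\infty\cap H^1$ data was known to leave $W^{1,p}$ for any $p<2$. There is a reason for this: Bru\`e and Nguyen \cite{BN} proved that if $\omega_0\in H^1$ is \emph{continuous}, then $\omega(t)\in W^{1,p}$ for all $p<2$ and all $t$. Thus the datum in Theorem \ref{thm:loss} is necessarily discontinuous at the origin.

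To lose a power at the length scale $e^{-N}$, one needs a strain of size $N$ that lasts for a time of order one. The Bahouri--Chemin cross \cite{BC}, which underlies \cite{KS,EJ,J}, provides such a strain. But $H^1$ data generate only a strain $o(\sqrt N)$ at the initial time. The sharp edges of the cross must therefore be made by the flow itself. This rests on three ideas.

First, suppose that the large scales stretch the fluid by a factor $e^L$ and then undo the stretching. While the fluid is stretched, a plane wave of amplitude $e^{-2L}$ can shear it by a prescribed amount, and such a wave is tiny in $H^1$. Two excursions give two transversal shears. The first writes the rows of a given pattern side by side, using fluid from a bump with small $H^1$ norm. The second stacks these rows. This produces essentially any bounded pattern spanning $cL$ dyadic scales (Lemma \ref{lem:key}).

Second, many such patterns, placed at successively smaller scales, can be chosen to produce a new excursion with stretching $e^{GL}$, where $G$ is a large constant. We iterate this. The stages take a summable amount of time, and the total number of scales is comparable to the last value of $L$.

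Third, used patterns must stop interfering. This follows from a Lipschitz estimate for the flow which holds no matter how thin the vorticity becomes (Lemma \ref{lem:thin}).

Several tools are borrowed. Plane waves on a linear flow go back to Kelvin, see \cite{CC}, and their transient growth is the Orr mechanism. Letting each scale drive the next is the strategy of \cite{BL,JK,CMZ}, and waves over linear backgrounds are also central to the three-dimensional blow-up constructions \cite{O,ABC}. Lemma \ref{lem:thin} is a variant of Chemin's striated regularity \cite{Ch}, and our stability estimates follow Yudovich \cite{Y} and Marchioro--Pulvirenti \cite{MP}.

\begin{nota}
We identify $\R^2$ with $\mathbb{C}$, and put $K(x)=x^\perp/(2\pi|x|^2)$ and $D(\lambda)=\mathrm{diag}(e^\lambda,e^{-\lambda})$. A trace-free matrix is written as $Mx=m\bar x+i\nu x$ with $m\in\mathbb{C}$ and $\nu\in\R$. We call it \emph{hyperbolic} if $\re m>0$ and $|\im m|+|\nu|\le\re m/100$. The unstable and stable cones are $\Cu_k=\{|x_2|\le k|x_1|\}$ and $\Cs_k=\{|x_1|\le k|x_2|\}$. The \emph{radius} of a function is the largest value of $|x|$ on its support, and $\|g\|_{\rm row}=\sup_{y_2}\int|g|\,dy_1$. The constants $C,c>0$ may change from line to line.
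\end{nota}

\section{Proof of Theorem \ref{thm:growth}}

We prove a perturbative statement which gives both theorems.

\medskip
\noindent\textbf{Claim.} Let $\bar\omega$ be a smooth solution of \eqref{eq:Euler}, and let $0<T\le1/2$. Suppose that $\bar\omega_0$ vanishes near $x_0$, and that the velocity gradient along the trajectory of $x_0$ is hyperbolic on $[0,3T]$. Then for every $\vartheta>0$ there are $r\in(0,\vartheta)$ and a smooth mean-zero $g$, supported in $B_{x_0}(\vartheta)$, with $|g|\le1$ and $\|g\|_{H^1}\le\vartheta$, such that the solution with datum $\bar\omega_0+g$ has the following property. For every $t\in[T,2T]$ there is a vector $v$ with $|v|\le r^{1+cT}$ and
\begin{equation}\label{eq:goal}
\big|\{x:\ |\omega(t,x+v)-\omega(t,x)|\ge|\ln r|^{-3}\}\big|\ge cr^2 .
\end{equation}
Here $c>0$ is an absolute constant.
\medskip

Replacing $\omega$ by $T\omega(Tt,\cdot)$, we work on the time interval $[0,3]$, and we then need $|g|\le T$.

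\subsection{Cells}

Given a continuous trace-free matrix $M(t)$, let $A'=MA$ with $A(0)=I$, and put $A(t,s)=A(t)A(s)^{-1}$. We call $d(t)=\ln|A(t)|$ the \emph{depth}. The \emph{short direction} is a unit vector minimizing $|A(t)e|$, and the \emph{long axis} is the major axis of the image of the unit disc.

A \emph{cell} over $M$ is an even, compactly supported solution on $\R^2$ of
\begin{equation}\label{eq:cell}
\pr_t\omega+(M(t)x+u)\cdot\nabla\omega=0,\qquad u=K*\omega .
\end{equation}
Its \emph{output} is $\delta M(t)=\nabla u(t,0)$. Thus
\begin{equation}\label{eq:output}
\delta m=\frac1{2\pi}\int\Psi(x)\,\omega(t,x)\,dx,\qquad \Psi(x)=\frac{-i}{\bar x^2},\qquad \delta\nu=\frac{\omega(t,0)}2 .
\end{equation}
The function $\Omega(t,y)=\omega(t,A(t)y)$ is transported by $U=A^{-1}u(Ay)$, whose flow we denote by $X$. Replacing $M$ by $M+\delta M$ replaces $A$ by $AB$, where $B(t)=\nabla X(t,0)$. Equation \eqref{eq:cell} and the output are invariant under dilations. We may also pass to coordinates rotating by $O(t)$, which replaces $A$ by $OA$.

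The first lemma allows us to insert a cell into an exact solution.

\begin{lemma}\label{lem:insert}
Let $\omega$ be a smooth solution of \eqref{eq:Euler} on a time interval $[0,T']$ with $T'\le3$. Let $c(t)$ be a trajectory, $M=\nabla u(t,c(t))$, and let $\varpi$ be a smooth mean-zero cell over $M$. Assume that $|\nabla u|,|\nabla K*\varpi|\le Q$ and $|\nabla\omega_0|\le e^N$, where $N\ge0$ and $Q\ge C$, and that the $C^1$ norm and the radius of $\varpi_0$ are at most $e^Q$. Put $r=e^{-N-C_0Q}$, with $C_0$ a large absolute constant. Let $\omega^+$ be the solution with datum $\omega_0+\varpi_0((x-c(0))/r)$, and let $c^+$ be its trajectory from $c(0)$. Then, up to errors at most $e^{-Q}$,
\begin{gather*}
\nabla u^+(t,c^+)=M+\delta M,\qquad \|\nabla u^+\|_{L^\infty}\le\|\nabla u\|_{L^\infty}+\|\nabla K*\varpi\|_{L^\infty},\\
\omega^+(t,c^++rx)=\omega(t,c)+\varpi(t,x)\quad\mbox{for }|x|\le e^{10Q}.
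\end{gather*}
\end{lemma}

\begin{proof}
We may assume $|\nabla u^+|\le3Q$, since the conclusion improves this bound. Write $\omega^+=\omega_o+\omega_i$, where the two terms are the old datum and the perturbation, transported by $u^+$. Then $|\nabla\omega_o|\le e^{N+CQ}$ and $|\nabla\omega_i|\le e^{CQ}/r$, and $\omega_i$ is supported within $re^{CQ}$ of $c^+$. As $\omega_i$ has mean zero, its velocity satisfies $\|u_i\|_{L^2}\le r^2e^{CQ}$.

The velocity $u_o$ solves the Euler equation with the force $-\omega_ou_i^\perp$. The energy estimate gives $\|u_o-u\|_{L^2}\le r^2e^{CQ}$. The $C^{1/2}$ seminorm of $\nabla(u_o-u)$ is at most $e^{N/2+CQ}$, so by interpolation
\[
|\nabla(u_o-u)|\le\eta:=(re^N)^{2/5}e^{CQ},\qquad |u_o-u|\le re^{CQ}.
\]
Hence the trajectory $c_o$ of $u_o$ from $c(0)$ stays within $re^{CQ}$ of $c$, and $\nabla u_o=M+O(\eta)$ within $re^{CQ}$ of $c_o$.

In the variable $(x-c_o)/r$, the function $\omega_i$ therefore solves \eqref{eq:cell} with an additional velocity of size $\eta e^{CQ}$ on its support. The same energy estimate and interpolation, now in the plane, show that it is within $\eta^ce^{CQ}$ of $\varpi$, and likewise for the velocities in $C^1$. Since $K*\varpi$ vanishes at the origin, the same bound holds for $(c^+-c_o)/r$. It remains to take $C_0$ large.
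\end{proof}

Each insertion increases $N$ by $CQ$. We will always take $Q$ much larger than $\int|M|$ and all other exponents in use, so the errors $e^{-Q}$ will not be mentioned again.

\medskip
\noindent\textbf{Parameters.} The construction has stages $j=2,\dots,J-1$. We fix absolute constants in the following order: small $\gamma$, small $\beta$, small $\beta'$, large $G$, small $\alpha$, and small $\ve_0$. We then choose a small $\rho$, a large $L_0$, and finally a large $J$, depending on the data of the Claim. Put $b_0=0$ and
\[
L_j=G^jL_0,\qquad b_j=\beta L_j\ \ (j\ge1),\qquad \sigma_j=\frac{\beta\beta'L_j}{100G^2},\qquad \delta_j=\frac1{10\min(j,J-j)^2}.
\]
During stage $j$ we abbreviate
\[
\delta=\delta_j,\quad \ve=\ve_0T\delta^6,\quad \ell=\beta'b_{j-1},\quad\Lambda=L_{j+1},\quad\kappa=\ve\Lambda,\quad\sigma=\sigma_{j-2}/4 .
\]
Thus $\Lambda,\ell,\sigma$ are comparable, $\kappa/\sigma\le C\ve_0\delta^6$ is as small as we wish, and $\sigma_{j+1}=\ell/100$. Since $L_0$ is large, $\ve\ge\Lambda^{-1/2}$. In particular $\ve\kappa\ge1$, and powers of $\Lambda$ and $1/\ve$ are absorbed by $e^{C\kappa}$. Constants multiplying $L_j$, $L_{j-1}$, $b_j$ or $\ell$ in an exponent do not depend on the parameters. Other constants may depend on $\gamma,\dots,\alpha$, except that those in $O(\alpha)$ do not depend on $\alpha$.

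\medskip
\noindent\textbf{Standard estimates.} In stage $j$ we always have $\int|M|\le C\Lambda$. The smooth cells satisfy $|\omega|\le2\ve$, and at some time their $C^2$ norm and radius are at most $e^{C\Lambda}$. By the usual logarithmic estimate and Gronwall's inequality, these bounds hold at all times, and
\[
\|\nabla u\|_{L^\infty}\le C\kappa .
\]
We may smoothly cut off $K$ for $|x|\le e^{-C'\Lambda}$. With $C'$ large the resulting errors are negligible, and we omit them. Then $\int_E|\nabla K|\le C\Lambda$ whenever $|E|\le e^{C\Lambda}$. In the same sense, cells which are merely bounded also have $C\kappa$-Lipschitz velocity.

If $\Phi,\Phi^*$ preserve area and $v=K*(g\circ\Phi^{-1}-g\circ\Phi^{*-1})$, then the identity $2\pi|K(a)-K(b)|=|a-b|/(|a||b|)$ gives
\begin{equation}\label{eq:MP}
\|v\|_{L^\infty}\le C\Lambda\|g\|_{L^\infty}\sup_{\supp g}|\Phi-\Phi^*|,\qquad \int_E|v|\le C\Lambda\int|g||\Phi-\Phi^*|.
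\end{equation}
Suppose that two cells differ by $g$ at one time, and that $\Phi$ is the flow of one of them from that time. By \eqref{eq:MP}, their flows differ by at most
\begin{equation}\label{eq:crude}
e^{\int|M|+C\kappa}\sup_t\|K*(g\circ\Phi^{-1})\|_{L^\infty}\le e^{\int|M|+C\kappa}\|g\|_{L^\infty}|\supp g|^{1/2}.
\end{equation}

\subsection{Thin vorticity}

We call $P\in SL_2(\R)$ a \emph{frame} on a time interval if
\[
A(t)P=R(t)D(\lambda(t)),\qquad |R|\le C,
\]
with $\lambda$ continuous, piecewise monotone, and $|\lambda'|\ge\sigma$. A \emph{stroke} is an interval with a frame in which $\lambda$ is monotone. A \emph{leg} is a stroke on which $\lambda$ does not change sign.

In a frame we define $\Omega$ using $AP$, and we use $x=D(\lambda)y$ as the Eulerian variable. The background velocity becomes $\lambda'(x_1,-x_2)$. The kernel becomes $R^{-1}K(Rx)$, which obeys the same bounds and is still denoted by $K$. We write $\Phi=D(\lambda)X$, labelling the particles by their $y$-position at the start of the interval. Every statement below has a version with the axes exchanged, and one with time reversed.

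We recall some elementary facts about an interval on which $M$ is hyperbolic with $\re m\ge2\sigma$. The angle $\theta$ of a solution of $v'=Mv$ obeys $\theta'=\im(me^{-2i\theta})+\nu$, and $(\ln|v|)'=\re(me^{-2i\theta})$. Hence the cones $\Cu_k$, $1/10\le k\le10$, are forward invariant, and the cones $\Cs_k$ are backward invariant. Vectors in these cones grow, forward and backward respectively, by a factor comparable to $e^{\lambda(t)-\lambda(s)}$, where
\[
\lambda(t)-\lambda(s)=\int_s^t\re m+O\Big(1+\int_s^t(|\im m|+|\nu|)\Big).
\]
We call $\int\re m$ the \emph{length} of the interval. Since $\kappa\ll\sigma$, the particles of a cell respect the same cones, and they grow at the same rate up to $O(\kappa)$.

Such an interval is a stroke, and the first axis of its frame may be any direction that starts in $\Cu_{10}$. It is also the union of at most two legs with orthogonal frames and $\lambda=d+O(1)$: the depth first decreases and then increases at the full rate. To see this, split the interval at the time when the two rows of $D(\lambda)P^{-1}$ have equal norms. Once the long axis is in $\Cu_{10}$, the depth increases, up to $O(1)$. Finally, for any $M$, the short direction turns with speed at most $C|M|e^{-2d}$ when $d\ge1$.

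\begin{lemma}\label{lem:leaves}
On a stroke with $\lambda$ increasing, $\Phi(t,\cdot)$ maps horizontal lines to graphs of slope at most $1$, stretching them by $e^{\lambda+O(\kappa)}$. Moreover $|\Phi(y)-\Phi(y')|\ge e^{-\lambda-C\kappa}|y_2-y_2'|$, and for bounded $g$ of radius at most $e^{C\Lambda}$,
\begin{equation}\label{eq:leaves}
\int\frac{|g(y')|\,dy'}{|\Phi(y)-\Phi(y')|}\le e^{\lambda+C\kappa}\|g\|_{\rm row},\qquad \int_{\{y_2\in E\}}\frac{dy}{|\Phi(y)|^2}\le e^{C\kappa}\int_E\frac{dy_2}{|y_2|}.
\end{equation}
\end{lemma}

\begin{proof}
The first statement is cone invariance for $\pr_1\Phi$. Since area is preserved, the vertical gap between neighbouring graphs is $e^{-\lambda+O(\kappa)}dy_2$. This gives the lower bound on distances, and hence the first inequality (with the kernel cut off as above). It also gives $|\Phi(y)|\ge e^{-C\kappa}(e^\lambda|y_1-a(t,y_2)|+e^{-\lambda}|y_2|)$ for some function $a$. Integrating in $y_1$ yields the second inequality.
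\end{proof}

We will also use the following identity, valid for every $A\in SL_2(\R)$ and immediate in polar coordinates:
\begin{equation}\label{eq:strip}
\int_{a<|y_1|<b}|Ay|^{-2}dy=2\pi\ln(b/a).
\end{equation}

We say that $\Omega$ has \emph{size} at most $S$ if it is a sum of two functions, each bounded by $2\ve$, whose $C^1$ norm multiplied by $1+{}$radius is at most $S$. This allows very long pieces of very small amplitude.

\begin{lemma}\label{lem:thin}
Consider a leg with $\lambda\ge0$, at the start of which $\Omega$ has size at most $S$, where $S\ge e^\kappa$. Then $|X-y|$, $|\nabla X|$ and the size of $\Omega$ are at most $S^C$ throughout the leg, and
\begin{equation}\label{eq:quiet}
|U_1|\le S^Ce^{-2\lambda},\qquad|\nabla u|\le C+S^Ce^{-2\lambda}.
\end{equation}
\end{lemma}

\begin{proof}
A disc of radius $\varrho$ is mapped by $D(\lambda)$ into a strip of width $2\varrho e^{-\lambda}$. The integral of $|x-x'|^{-1}$ over its image is at most $C\Lambda\varrho e^{-\lambda}$. Hence the largest displacement $\mathcal D=\sup|X-y|$ satisfies $\mathcal D'\le C\Lambda S+C\kappa\mathcal D$, and so $\mathcal D\le S^C$. Let $\Omega_0$ be the value of $\Omega$ at the start of the leg. It follows that
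\begin{equation}\label{eq:width}
|K|*\big((|\Omega_0|+|\nabla\Omega_0|)\circ\Phi^{-1}\big)\le S^Ce^{-\lambda}.
\end{equation}
For any vector field $V$ we have
\begin{equation}\label{eq:comm}
V\cdot\nabla u(x)=\int(V(x)-V(x'))\cdot\nabla K(x-x')\,\omega(x')\,dx'+K*\operatorname{div}(V\omega).
\end{equation}

Suppose first that $\lambda$ decreases. Gronwall's inequality gives $|\pr_2\Phi|\le e^{-\lambda+C\kappa}$, so $|\pr_2X|\le e^{C\kappa}$. The field $V=\pr_1\Phi\circ\Phi^{-1}$ is divergence free, and $V\cdot\nabla\omega=\pr_1\Omega_0\circ\Phi^{-1}$. By \eqref{eq:width} and \eqref{eq:comm}, the quantity $a=\|V-e^\lambda e_1\|_{L^\infty}$ satisfies
\[
a'\le(|\lambda'|+C\kappa)a+S^Ce^{-\lambda}.
\]
It vanishes initially, so $e^\lambda a\le S^C$. This bounds $\pr_1X$.

Suppose next that $\lambda$ increases. Write $\pr_1\Phi=\mathcal JV$ with $V=(1,p)$. By Lemma \ref{lem:leaves}, $|p|\le1$ and $\mathcal J=e^{\lambda+O(\kappa)}$. Along trajectories,
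\[
\dot p=-2\lambda'p+V\cdot\nabla u_2-p\,V\cdot\nabla u_1,\qquad V\cdot\nabla\omega=\mathcal J^{-1}\pr_1\Omega_0\circ\Phi^{-1}.
\]
Let $a=\|\nabla p\|_{L^\infty}$. Differentiating \eqref{eq:comm} gives $|\nabla(V\cdot\nabla u)|\le C\kappa a+S^Ce^{-\lambda}$. The background damps $\pr_1p$ at the rate $3\lambda'$ and $\pr_2p$ at the rate $\lambda'$. Therefore $a'\le-(\lambda'-C\kappa)a+S^Ce^{-\lambda}$, and $a\le S^Ce^{-\lambda}$.

Returning to \eqref{eq:comm} and using \eqref{eq:width}, we find $|V\cdot\nabla u|\le S^Ce^{-2\lambda}$. Hence $|p|\le S^Ce^{-2\lambda}$, which bounds $\pr_1X$. Finally, $\det\nabla\Phi=1$ gives $\pr_2\Phi=a_1V+\mathcal J^{-1}e_2$, where $|a_1|\le e^{\lambda+C\kappa}$ by Gronwall's inequality. This bounds $\pr_2X$.

The bound on the size follows. By \eqref{eq:width} we have $|u|\le S^Ce^{-\lambda}$. Since $\pr_1\omega=e^{-\lambda}\pr_1\Omega$, the same estimate gives $|\pr_1u|\le S^Ce^{-2\lambda}$. The derivative $\pr_2u$ is then determined by the divergence and the curl, and \eqref{eq:quiet} follows.
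\end{proof}

\subsection{Excursions and shears}

We say that $M$ is \emph{$j$-ready} if there are times $0=t_0<t_1<\dots<t_j\le1$ and intervals $F_i\subset(t_{i-1},t_i)$, called reversals, such that (R1)--(R3) hold for $1\le i\le j$ and (R4) holds.
\begin{itemize}
\item[(R1)] On $[t_{i-1},t_i]\setminus F_i$, $M$ is hyperbolic and $\sigma_{i-1}/2\le\re m\le L_i^2$. Also $\int_{F_i}(|M|+\sigma_i)\le C$.
\item[(R2)] The parts of $[t_{i-1},t_i]$ before and after $F_i$ have lengths $L_i-b_{i-1}$ and $L_i-b_i$, up to $O(\alpha L_i)$. On these parts $\int(|\im m|+|\nu|)=O(\alpha L_i)$.
\item[(R3)] The long axis of $A(t_i)$ makes an angle between $\pi/6$ and $\pi/3$ with the horizontal.
\item[(R4)] On $[t_j,3-t_j]$ we have $|\nu|\le1$, $|\arg m|\le\alpha_j$ and $|\re m-\sigma_j|\le\alpha_j\sigma_j$. Here $\alpha_j=\alpha(\frac12+\sum_{2\le i<j}\delta_i)\le\alpha$.
\end{itemize}
By (R3), the depth decreases between $F_i$ and $t_i$, and increases after $t_i$. So during the $i$-th \emph{excursion} $[t_{i-1},t_i]$, the depth rises from $b_{i-1}$ to $L_i$ and returns to $b_i$, up to $O(\alpha L_i)$. We take $\alpha$ so small that $O(\alpha\Lambda)$ is much smaller than $\ell$.

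The \emph{cap} of the excursion is the interval $[s^-,s^+]$ on which the depth exceeds $\gamma L_i$; its endpoints matter only up to $O(\alpha L_i)$ in depth. An orthogonal matrix whose second column is the short direction at a time in $F_i$ is a frame on the cap, with $\lambda=d+O(1)$. The cap then consists of two legs, the bounded motion during $F_i$ being absorbed into $R$.

In the next two lemmas $i\in\{j-1,j,j+1\}$. We assume (R1) and (R2) up to the index $i$, and (R3) up to $i-1$. We put $L=L_i$.

\begin{lemma}\label{lem:shear}
Let $e^{b_i}\le S\le e^{\gamma^2L}$ and $d(t_i)\le\ln S$. Let $P$ be a frame on the cap with $|P|\le S$ and $\lambda=d+O(\ln S)$. Let $\Omega^0$ be a cell, possibly zero, whose $C^1$ norm and radius at time $s^-$ are at most $S$, and whose $C^2$ norm is then at most $e^{C\gamma L}$. Let $h$ be a smooth odd function whose $C^3$ norm and radius are at most $S$. Then there is a cell $\Omega^1+W$, both terms being transported by its flow, with the following properties.
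\begin{enumerate}
\item[(i)] $\Omega^1(s^-)=\Omega^0(s^-)$. On $[0,s^-]$, the functions $\Omega^1-\Omega^0$ and $W$, and the change in the output, are at most $e^{-L/4}$. At time $0$ these two functions are at most $e^{-L/4}$ in $H^1$.
\item[(ii)] $W(s^-)$ has mean zero, is supported in $\supp h\times\R$, and has size at most $S^C$. At all times $|W|\le e^{-1.9L}$, and the velocity generated by $W$ is at most $e^{-0.9L}$.
\item[(iii)] Let $g$ be the convolution of $\int\Omega^0(s^-)\,dy_2$ with $(s^+-s^-)\,\mathrm{p.v.}\frac1{2\pi y_1}$. On $\supp\Omega^0(s^-)$, the flow across the cap is the shear $y\mapsto(y_1,y_2+h(y_1)+g(y_1))$, up to $S^{-100}$. Moreover
\[
\Omega^1(s^+,y)=\Omega^0\big(s^-,y_1,y_2-h(y_1)-g(y_1)\big)+O(S^{-100}).
\]
\item[(iv)] On the cap, $W$ contributes $\phi(t)h'(0)\,e_2\otimes e_1$ to $\nabla U(t,0)$, where $\phi\ge0$ and $\int\phi=1$, up to an error whose time integral is at most $S^{-100}$.
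\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathcal I=\int_{s^-}^{s^+}|APe_2|^{-2}dt$ and $\phi=|APe_2|^{-2}/\mathcal I$. Then $\phi\approx e^{2\lambda}/\mathcal I$, and (R1) gives $\mathcal I\ge e^{2\max\lambda}L^{-3}\ge e^{1.95L}$. With an even cutoff $\chi$ equal to $1$ near $0$, and a large absolute constant $C_1$, we prescribe
\[
W(s^-,y)=\mathcal I^{-1}h'(y_1)\chi(y_2/\varrho),\qquad\varrho=\mathcal IS^{C_1},
\]
and solve \eqref{eq:cell} in both directions of time. This gives (ii).

We have $\int_0^{s^-}|M|\le C\gamma L$. By \eqref{eq:crude}, the flows with and without $W$ differ on $[0,s^-]$ by at most $e^{-0.8L}$. On this interval $C^2$ norms are at most $e^{C\gamma L}$, and gradients grow by at most this factor. Interpolation gives (i).

On the cap, Lemma \ref{lem:thin} applies. Particles move by at most $S^C$ vertically and $S^Ce^{-\gamma L}$ horizontally. Since $\gamma$ is small, $S^C\le e^{\gamma L/100}$.

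Without the cutoff, the plane wave $\mathcal I^{-1}h'(y_1)$ would generate exactly $U=(0,\phi h(y_1))$. To estimate the part removed by the cutoff, move the derivative from $h$ to the kernel. For $|y|\le S^C$, this part contributes at most $CS^2e^{4\lambda}/(\mathcal I\varrho)$ to $U$ and to $\nabla U$. The time integral of this bound is at most $CL^3S^{2-C_1}$.

Next, $|W(t)-W(s^-)|\le\mathcal I^{-1}S^Ce^{-\gamma L}$, and this difference is supported in $|y_1|\le2S$. It contributes at most $\phi S^Ce^{-\gamma L}$ to $U$ and to $\nabla U$. This proves (iv), and identifies the velocity due to $W$.

Finally, the stream function of $\Omega^1$ is its convolution with $\frac1{2\pi}\ln|APy|$. Up to an additive constant, this kernel differs from $\frac1{2\pi}\ln|y_1|$ by at most $S^Ce^{-\lambda}$ in $L^1(|y|\le S^C)$. So the contribution of $\Omega^1$ to $U_2$ is the convolution of $\int\Omega^1dy_2$ with $\mathrm{p.v.}\frac1{2\pi y_1}$, up to $S^Ce^{-\lambda}$. This marginal is $S^C$-Lipschitz. Tested against Lipschitz functions, it changes in time by at most $S^Ce^{-\gamma L}$. By interpolation its Hilbert transform changes by at most $e^{-\gamma L/10}$. Integrating along trajectories gives (iii), once $C_1$ is large enough.
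\end{proof}

\begin{lemma}\label{lem:align}
If $d(t_i)\le Cb_i$, then inserting one cell makes (R3) hold for the index $i$. Its amplitude, its output, its initial $H^1$ norm, and $|B-I|$ on $[0,t_{i-1}]$ are at most $e^{-L/5}$.
\end{lemma}

\begin{proof}
Use the orthogonal frame $P$ on the cap, and let $v_k=A(t_i)Pe_k$. The depth drops by almost $L$ after $F_i$. So just after $F_i$ the long axis is close to the stable direction, and $APe_2$ is transversal to it. Thus $v_2$ is nearly horizontal, and $|v_2|=e^{-b_i+O(\alpha L)}$ by (R2). There is a unique $s$ for which $v_1+sv_2$ is parallel to $(1,1)$. It satisfies $|s|\le e^{Cb_i}$ and $|v_1+sv_2|\approx|v_2|^{-1}$.

Apply Lemma \ref{lem:shear} with $\Omega^0=0$, $h=sy_1\chi(y_1)$ and $S=e^{C'b_i}$. On $[0,t_i]$ outside the cap we have $|A|\le e^{C\gamma L}$, so $\nabla U(t,0)$ is negligible there. By (iv), $B(t_i)=I+s\,e_2\otimes e_1+O(S^{-90})$ in the frame $P$. The new long axis is therefore nearly parallel to $(1,1)$.
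\end{proof}

\subsection{Prescribing the vorticity}

Fix a smooth function $0\le\chi_\rho\le1$, supported in the unit disc and equal to $1$ on $B_0(\rho)$, with $\|\nabla\chi_\rho\|_{L^2}^2\le C/|\ln\rho|$. The next lemma says that, after two excursions, an essentially arbitrary bounded vorticity can be imitated at this small cost in $H^1$.

\begin{lemma}[Key Lemma]\label{lem:key}
Let $j\ge2$, and assume (R1)--(R3) for $i\le j$. Let $t_j<t'\le t''$, with $\int_{t_j}^{t'}|M|\le\ell$. Let $f$ be even and satisfy
\[
|f|\le\ve,\qquad\supp f\subset\Cs_1\cap\{e^{-3\ell}\le|x|\le e^{3\ell}\},\qquad\int|f||x|^{-2}dx\le C\ve\kappa .
\]
Let $\omega^*$ be the bounded solution of \eqref{eq:cell} with $\omega^*(t_j)=f$, and let $\delta M^*$ be its output. If $t''>t'$, assume also that $M$ is hyperbolic on $[t_j,t'']$ with $\re m\ge2\sigma$, and that $\supp\omega^*(t')\subset\Cu_1$. Then there is a smooth mean-zero cell with the following properties.
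\begin{enumerate}
\item[(i)] $|\delta M-\delta M^*|\le C$ on $[t_j,t'']$, and $|\delta M|\le C\ve\kappa$ on $[t_{j-1},t_j]$. On $[0,t_{j-1}]$ we have $|\delta M|+|B-I|\le e^{-b_{j-1}}$. Also $|\delta\nu|\le e^{-L_{j-1}}$.
\item[(ii)] $|B(t_j)|\le e^{Cb_j}$, and the $C^1$ norm and radius of $\Omega(t_j)$ are at most $e^{CL_j}$.
\item[(iii)] Up to an error $e^{-L_{j-1}/5}$ in $L^\infty\cap H^1$, the initial datum vanishes on the unit disc, is bounded by $\ve$, and has gradient at most $C\ve\|\nabla\chi_\rho\|_{L^2}$ in $L^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $b=b_{j-1}$, $L'=L_{j-1}$ and $L=L_j$. Let $[s_1^-,s_1^+]$ and $[s_2^-,s_2^+]$ be the caps of the last two excursions. Choose
\[
\ell\ll\ell_1\ll\ell_2\ll\ell_3\ll\ell_4\ll b,
\]
where each ratio is a large absolute constant; this fixes $\beta'$. Put $w=e^{-b}$, $\eta=e^{-10b}$ and $Z=e^{10b}$. If $t''>t'$, we move $t'$ forward until the length has increased by $C'\ell$, with $C'$ a large constant, or until $t'=t''$.

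\medskip
\noindent\textbf{Step 1: a common frame.} Let $e$ and $e'$ be the short directions at times in $F_{j-1}$ and $F_j$. Rotate the $y$-plane so that $e=e_2$. Let $P$ be the lower triangular matrix with unit diagonal whose first column is parallel to $e'$.

Between the two reversals, $Ae$ expands and $Ae'$ contracts at the full rate. Hence $|APe_1||APe_2|\approx1$ there. At $F_j$ we have $|Ae|=e^{L-2b}$ and $|Ae'|=e^{-L}$, so $|P|=e^{2b}$; all exponents here hold up to $O(\alpha L)$. The product stays bounded from $s_1^-$ to $F_{j-1}$, since $|Ae|\approx e^{-d}$ and $d\ge2b$ there. It also stays bounded from $F_j$ to $t_j$. Indeed, $Ae'$ expands there, while $Ae$ contracts, because $Ae$ is nearly parallel to the long axis at time $t_j$ and (R3) holds.

Thus $P$ is a frame on $[s_1^-,t_j]$. The function $\lambda$ rises to $L'$, falls to $2b-L$, and rises to $\lambda(t_j)=2b-b_j$. The coordinate $y_1$ is the same as in the orthogonal frame.

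On the last stroke we will use
\[
\hl=\lambda-\lambda(t_j),\qquad Y_1=y_1/w,\qquad Y_2=y_2/(we^{2\lambda(t_j)}).
\]
Then $D(\lambda)y$ is a fixed multiple of $D(\hl)Y$. By dilation invariance we may regard $D(\hl)Y$ as the Eulerian variable, and we place $f$ at this scale. The vector $R(t_j)e_1$ is nearly horizontal, so $|Y_2|\ge c|Y|$ on $\supp f$.

\medskip
\noindent\textbf{Step 2: the rows of the pattern.} Mollify $f$ at the scale $e^{-\ell_1}$, and solve backward from $t_j$ until $\hl=-\ell_2$. By Lemma \ref{lem:thin}, the $C^1$ norm and radius of the result $\Omega$ are at most $e^{C\ell_1}$. Add to it the function
\[
-\Big(\int\Omega\,dY_1\Big)\,e^{-\ell_3}\chi_0(e^{-\ell_3}|Y_1|),
\]
where $\chi_0$ is a bump function on $[1,2]$ with integral $1/2$. All horizontal integrals now vanish, and the size is still at most $e^{C\ell_1}$. Let $\Omega^\sharp$ be the cell passing through this state.

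By \eqref{eq:crude}, the added function changes the flow between that time and $t'$ by at most $e^{-\ell_3/3}$. By \eqref{eq:MP} and \eqref{eq:crude}, the mollification changes the flow on $[t_j,t']$ by at most $e^{-\ell_1/2}$. Hence $|\delta M^\sharp-\delta M^*|\le1$ on $[t_j,t']$. Before $t_j$, the particles coming from $f$ recede from the origin in the stable cone as time runs backward. So $|\delta M^\sharp|\le C\ve\kappa$ on $[s_2^+,t_j]$.

By Lemma \ref{lem:thin} and cone invariance, $\Omega^\sharp(s_2^+)$ has size at most $e^{C\ell_1}$ and is supported in $\mathcal B\cup\mathcal B'$, where
\[
\mathcal B=\{|Y_1|\le e^{C\ell_1},\ Y_2\in\mathcal Z\},\qquad\mathcal B'=\{\tfrac12\le e^{-\ell_3}|Y_1|\le3,\ Y_2\in\mathcal Z\},\qquad\mathcal Z=\{e^{-5\ell}\le|Y_2|\le e^{5\ell}\}.
\]
Before the time when $\hl=-\ell_2$, particles move vertically by at most $e^{-2\ell_2+C\ell_1}$, by \eqref{eq:quiet}. The horizontal integrals of $\Omega^\sharp(s_2^+)$ are $e^{C\ell_1}$-Lipschitz in $Y_2$. By interpolation they are at most $e^{-\ell_2/2}$.

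Cut the upper half of $\mathcal Z$ into intervals $I_k$ of length about $e^{-\ell_2}$, $k\ge1$. For each $k$, restrict $\Omega^\sharp(s_2^+)$ to one horizontal line in $I_k$, and correct the integral to zero by a small bump in the range of $\mathcal B'$. Divide the line into blocks of length $e^{-\ell_4}$. On each block, replace the function by $\pm\ve$ times the indicator of an initial subinterval, keeping the same integral. Call the result $\mathcal R_k$, and put
\[
\mathcal R(Y_1)=\sum_k\mathcal R_k(Y_1-ke^{\ell_4}).
\]
Each $\mathcal R_k$ has integral zero. The function $\mathcal R$ takes the values $0,\pm\ve$, and $\|\mathcal R\|_{L^1}\le e^{2\ell_2}$. Its radius and its number of jumps are at most $e^{2\ell_4}$.

\medskip
\noindent\textbf{Step 3: the supply of vorticity.} Let $\psi(y)=\chi_\rho(y-2e_2)-\chi_\rho(y+2e_2)$. In the orthogonal frame, prescribe at time $s_1^-$ the state
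\[
\bar\Omega=\ve\psi(y-Ze_1)+\ve\psi(-y-Ze_1).
\]
We show that it hardly changes on $[0,s_1^-]$.

For any $A\in SL_2(\R)$, convolution with $Ay/|Ay|^2$ maps $L^2$ of one disc of radius $4$ to $L^2$ of any other, with norm at most $C/|A|$. Indeed, after rotations $A$ is diagonal. For fixed $y_2$, the kernel is then $|A|^{-1}$ times a Poisson kernel and its conjugate in $y_1$. It follows that $\Omega\mapsto U$ is bounded on $H^k$ of the two discs around $\pm Ze_1$, uniformly in $A$.

Moreover, $\bar\Omega$ is the $y_2$-derivative of a function supported in these discs, and $\pr_2\ln|Ay|=Ae_2\cdot Ay/|Ay|^2$. So the velocity $U$ generated by $\bar\Omega$ is at most $C_\rho\ve|Ae_2|/|A|$ in $H^4$ of the discs. The bound on the turning of the short direction, together with (R1)--(R3), gives
\[
\frac{|Ae_2|}{|A|}\le C(e^{-2d}+e^{-b_1})\quad\mbox{on }[0,s_1^-].
\]
The time integral of the right side tends to zero as $L_0\to\infty$, uniformly in $j$. The standard $H^3$ energy estimate for $\Omega-\bar\Omega$ now shows that this difference is $o(\ve)$ in $H^3$, and that the support stays in the two discs. The only later changes to the initial datum come from Lemma \ref{lem:shear}(i). This proves (iii).

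\medskip
\noindent\textbf{Step 4: the first shear.} From now on we use the frame $P$. Let $\mathcal H$ be the set of functions $h$ on $[Z-2,Z+2]$ with $|h|\le CZ/\eta$ and $|h^{(k)}|\le C\eta^{-k}$ for $1\le k\le4$, closed in $C^3$. It is compact and convex.

Given $h\in\mathcal H$, apply Lemma \ref{lem:shear} on the first cap, with $S=e^{Cb}$. The shear profile is $h$ plus the linear function coming from $P$, cut off outside $[Z-1,Z+1]$ and extended oddly. The vertical integrals of $\bar\Omega$ vanish, so $g=0$. Apart from the wave and an error $O(S^{-100})$, the state at time $s_1^+$ is
\[
\Omega_h(y)=\ve\psi(y_1-Z,y_2-h(y_1))+\mbox{its reflection in the origin}.
\]

Put $\mu=e^{-2\lambda}$, and let $s_*$ be the time after $s_1^+$ at which $\mu=8\eta/\rho$. We claim that
\begin{equation}\label{eq:pixel}
|X_1(s_*,y)-y_1|=o(\eta),\qquad|X_2(s_*,y)-y_2|=o(1)
\end{equation}
as $L_0\to\infty$, uniformly in $y$, $h$ and $j$. In the proof of \eqref{eq:pixel}, constants may depend on $\rho$.

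Let $U^0(t)$ be the velocity generated by the fixed function $\Omega_h$. We have $\Omega_h=\pr_2\mathcal G$, where $|\mathcal G|\le C$, $|\pr_1\mathcal G|\le C/\eta$, and the support of $\mathcal G$ meets vertical lines in sets of bounded length. The kernel $k=\ln|APy|$ satisfies
\[
|\pr_1^a\pr_2^{a'}k|\le C\mu^{a'}(|y_1|+\mu|y_2|)^{-a-a'},\qquad a+a'\ge1.
\]
In $2\pi U^0_1=-\pr_2k*\pr_2\mathcal G$, cut the kernel smoothly at $|y_1|=\mu$ and integrate the far part by parts. This gives $|U_1^0|\le C\mu$. In $2\pi U^0_2=\pr_2k*\pr_1\mathcal G$, do the same at $|y_1|=\eta$. This gives $|U^0_2|\le C(\mu/\eta)\ln(2+\eta/\mu)$.

As $\lambda'\le-\sigma$, the flow $X^0$ of $U^0$ satisfies
\[
\eta^{-1}|X_1^0-y_1|+|X^0_2-y_2|\le C\sigma^{-1}(\mu/\eta)^{1/2}.
\]
The difference $\Omega_h\circ(X^0)^{-1}-\Omega_h$ obeys the same bound. Its support has bounded vertical sections, so it generates an Eulerian velocity at most $C\Lambda e^{-\lambda}\sigma^{-1}(\mu/\eta)^{1/2}$. The wave and the error $O(S^{-100})$ generate a velocity at most $e^{-\lambda}S^{-90}$, by Lemma \ref{lem:shear}(ii) and \eqref{eq:leaves}. By \eqref{eq:MP}, the quantity $a=e^\lambda\|D(\lambda)(X-X^0)\|_{L^\infty}$ satisfies
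\[
a'\le C\kappa a+C\Lambda\sigma^{-1}(\mu/\eta)^{1/2}+S^{-90}.
\]
The function $\mu^{1/2}$ grows at a rate at least $\sigma\gg\kappa$. Hence $a(s_*)\le C\Lambda\sigma^{-2}+S^{-80}=o(1)$, and \eqref{eq:pixel} follows.

Now consider the particles that lie on the axis $y_2=0$ at time $s_2^-$. By Lemma \ref{lem:leaves} with time reversed, at time $s_1^+$ they form a graph $y_2=\zeta(y_1)$ through the origin. The particle with abscissa $y_1$ arrives at an abscissa $\xi(y_1)$, with $\xi'=e^{O(\kappa)}$. At time $s_*$ these particles form a graph of slope at most $1/\mu=\rho/(8\eta)$ in the $y$-plane. By \eqref{eq:pixel},
\[
|\zeta(y_1)-\zeta(y_1')|\le\rho/2\qquad\mbox{whenever }|y_1-y_1'|\le\eta .
\]
Let $h^+$ be the mollification at the scale $\eta$ of
\[
\zeta(y_1)-\frac2\ve\,\mathcal R\Big(\frac{\xi(y_1)-\xi(Z)}{w}\Big).
\]
The preceding bound shows that $h^+\in\mathcal H$. The map $h\mapsto h^+$ is continuous, so Schauder's theorem gives a fixed point $h$.

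Except within $\eta$ of a jump, $\zeta-h$ is then within $\rho/2$ of $2\mathcal R/\ve$. Also, $\mathcal R\ne0$ only where $|y_1-Z|\ll\rho$. By the definition of $\psi$, the vorticity on the axis at time $s_2^-$ is therefore
\begin{equation}\label{eq:library}
\mathcal R(Y_1-Y_0)+\mathcal R(-Y_1-Y_0),\qquad Y_0=\xi(Z)/w .
\end{equation}
The error is $O(S^{-100})$, except within $\eta e^{C\kappa}/w$ of the jumps.

Up to time $s_2^-$, all the vorticity stays in the two strips
\begin{equation}\label{eq:strips}
\big||y_1|-Z\big|\le e^{C\kappa}.
\end{equation}
Indeed, for $\lambda\ge0$ we have $|U_1|\le C\|u\|_{L^\infty}\le C$. For $\lambda\le0$, vorticity in two vertical strips of width $a$ gives $|U_1|\le C\kappa a$. The same bounds give $\xi(Z)=Z+O(e^{C\kappa})$. By Lemma \ref{lem:thin}, the $C^1$ norm and radius at time $s_2^-$ are at most $e^{CL'}$.

\medskip
\noindent\textbf{Step 5: the second shear.} Apply Lemma \ref{lem:shear} on the second cap, with the axes exchanged and $S=e^{Cb_j}$. In the variables $Y$, the profile $H(Y_2)$ is odd, vanishes outside $\mathcal Z$, and equals $-Y_0-ke^{\ell_4}$ on $I_k$. The only exceptions are transition intervals of length $e^{-\ell_4}$ at the ends of the $I_k$.

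The additional shear $g$ is odd. In the variables $y$ it satisfies $|g|\le e^{C\kappa}$ and $|g(y_2)|\le e^{CL'}|y_2|^{1/2}$. So at heights outside $\mathcal Z$, the vorticity is still confined as in \eqref{eq:strips}.

Since $G$ is large, $|Y_2|\le e^{3L'}$ implies $|y_2|\le e^{-b_j}$. At these heights, both $g$ and the dependence of $\Omega(s_2^-)$ on $y_2$ are negligible. So at time $s_2^+$, each horizontal line with $|Y_2|\le e^{3L'}$ carries the function \eqref{eq:library} translated by $H(Y_2)$, up to an error of row norm at most $e^{-\ell_4}$. This error is bounded by $e^{-b}$ except on tiny intervals around the jumps. The second wave is negligible from now on, by Lemma \ref{lem:shear}(ii).

Apart from this error, we split $\Omega(s_2^+)$ into four parts:
\begin{itemize}
\item the \emph{main part}, consisting of $\mathcal R_k(Y_1)$ at the non-transition heights in $I_k$, and its reflection;
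\item everything at the transition heights, which has $L^1$ norm at most $e^{-\ell_4/2}$;
\item the \emph{other rows}: the remaining translates of the $\mathcal R_k$ and of their reflections at heights $|Y_2|\le e^{L'}$, all centred at $|Y_1|\ge e^{\ell_4}$;
\item everything at heights $|Y_2|>e^{L'}$.
\end{itemize}
By Step 2, the main part differs from $\Omega^\sharp(s_2^+)$ by a sum of three terms. The first has row norm at most $e^{-\ell_2/2+C\ell_1}$. The second has $L^1$ norm at most $e^{-\ell_4/2}$. The third is $\pr_1\mathcal G_1$ with $|\mathcal G_1|\le e^{-\ell_4}$.

\medskip
\noindent\textbf{Step 6: comparison with $\Omega^\sharp$.} Label particles by their position $Y$ at time $s_2^+$, and let $\Phi,\Phi^\sharp$ be the two flows. First take $t\le t_j$, so that $\hl\le0$.

Every row has norm at most $e^{C\kappa}/w$. By \eqref{eq:leaves}, $|u|\le e^{\hl+C\kappa}/w$, and hence
\[
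|\Phi-D(\hl)Y|\le e^{\hl+C\kappa}/w .
\]
In particular, \eqref{eq:strips} persists for particles with labels outside $\mathcal Z$.

The vorticity at heights $|Y_2'|\ge a$ is even, so its velocity vanishes at the origin. By Lemma \ref{lem:leaves}, its velocity at a particle with $|Y|\le a/2$ is at most
\[
C\int_{|Y_2'|\ge a}\frac{|\Phi(Y)|\,|\Omega(Y')|\,dY'}{|\Phi(Y)-\Phi(Y')||\Phi(Y')|}\le e^{\hl+C\kappa}\,\frac{|Y|+w^{-1}}{wa}.
\]
Use this with $a=e^{3L'}$, and use \eqref{eq:leaves} for the lower heights, whose rows have norm $Ce^{2\ell_2}$. We obtain the better bound
\begin{equation}\label{eq:dev}
|\Phi-D(\hl)Y|\le e^{\hl+3\ell_2}\qquad\mbox{for }|Y|\le2e^{L'}.
\end{equation}
With $a=e^{L'}$, we see that the fourth part acts on $\mathcal B\cup\mathcal B'$ with velocity at most $e^{\hl-L'/2}$.

Each of the other rows has integral zero. Its particles stay within $e^{\hl+\ell_3+C\kappa}$ of the particle at its centre. By \eqref{eq:dev}, these rows together act on a particle of $\mathcal B\cup\mathcal B'$ with velocity at most
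\[
e^{\hl+\ell_3+2\ell_2+C\kappa}\int\frac{dY_2'}{(e^{\hl+\ell_4}+e^{-\hl}|Y_2-Y_2'|)^2}\le e^{\hl-\ell_4/2}.
\]

We measure the remaining terms in $L^1(\phi\,dY)$, where $\phi=1_{\mathcal B}+|\Omega^\sharp(s_2^+)|/\ve$. This weight is bounded by $2$, and its mass and row norm are at most $e^{C\ell_1}$. A term of small row norm is handled directly by \eqref{eq:leaves}. A term of small $L^1$ norm is handled by Fubini's theorem and \eqref{eq:leaves} applied to $\phi$. The term $\pr_1\mathcal G_1$ is transported to the divergence of $(\mathcal G_1\pr_1\Phi)\circ\Phi^{-1}$, so its velocity is at most $e^{\hl-\ell_4+C\kappa}$.

In total, $(\Omega-\Omega^\sharp)(s_2^+)\circ\Phi^{-1}$ generates a velocity at most $e^{\hl-\ell_2/2+C\ell_1}$ in $L^1(\phi\,dY)$. By the second inequality in \eqref{eq:MP}, the quantity $a=\int|\Phi-\Phi^\sharp|\phi\,dY$ satisfies $a'\le(\hl'+C\kappa)a+e^{\hl-\ell_2/2+C\ell_1}$. Therefore
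\begin{equation}\label{eq:L1}
\int|\Phi-\Phi^\sharp|\,\phi\,dY\le e^{\hl-\ell_2/3}.
\end{equation}
The flows from $t_j$ to any time in $[t_j,t']$ are bi-Lipschitz with constant $e^{C\ell}$. So the bounds on the velocities persist there, with $\hl=0$ and an extra factor $e^{C\ell}$. Gronwall's inequality then extends \eqref{eq:L1} to $[t_j,t']$.

Both flows are $e^{\hl+C\ell}$-Lipschitz in $Y_1$. By \eqref{eq:L1} and Chebyshev's inequality, at each time $t\le t'$ there is a set of \emph{bad} heights in $\mathcal Z$, of measure at most $e^{-\ell_2/6}$, outside of which
\begin{equation}\label{eq:good}
|\Phi-\Phi^\sharp|\le e^{\hl-\ell_2/20}\quad\mbox{on }\mathcal B .
\end{equation}

\medskip
\noindent\textbf{Step 7: the output.} For $s_2^+\le t\le t'$ we use \eqref{eq:output}, written as an integral of $\Psi(\Phi(Y))$ against $\Omega(s_2^+)$. Vorticity of amplitude $e^{-b}$ contributes at most $C\Lambda e^{-b}$. Three further contributions are exponentially small in absolute value:
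\begin{itemize}
\item[(a)] the heights outside $\mathcal Z$, by \eqref{eq:strips} and \eqref{eq:strip};
\item[(b)] the transition heights and the bad heights, by the second inequality in \eqref{eq:leaves};
\item[(c)] the particles at the other heights in $\mathcal Z$ with $|Y_1|\ge e^{\ell_3}/3$, which contribute at most $e^{3\ell_2-\ell_3}$ by \eqref{eq:dev}.
\end{itemize}
After $t_j$, each of these bounds loses only a factor $e^{C\ell}$.

What remains lies in $\mathcal B$, where $|\Phi^\sharp|\ge e^{-\hl-C\ell}$. By \eqref{eq:good} we may replace $\Phi$ by $\Phi^\sharp$. We may then replace the vorticity by $\Omega^\sharp$, using Step 5 and integrating the term $\pr_1\mathcal G_1$ by parts. Thus $|\delta M-\delta M^\sharp|\le1$ on $[s_2^+,t']$.

Next suppose $t'<t\le t''$, so that $M$ is hyperbolic from $s_2^+$ to $t$. For (a), note that at time $t_j$ the strips are nearly parallel to the long axis. This direction lies in $\Cu_{10}$, so we can apply \eqref{eq:leaves} to the stroke starting at $t_j$ with it as first axis. For (b), use the bad heights of time $t'$ and apply \eqref{eq:leaves} to the stroke starting at $s_2^+$. The particles in (c) are in the unstable cone at time $t_j$, and they recede from the origin afterwards.

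By \eqref{eq:good}, and the Lipschitz bound for $\Phi^\sharp$ from Lemma \ref{lem:thin}, the remaining particles are within $e^{-\ell_1/3}$ of $\supp\omega^*$ at time $t'$. Since we moved $t'$ forward, both sets then lie in $\Cu_2$ at distance at least $e^{C'\ell/2-C\ell}$ from the origin. Their mass is at most $e^{C\ell}$, with $C$ independent of $C'$. So both outputs are at most $C$ on $[t',t'']$.

It remains to treat the earlier times. On the second cap, $|\delta M|\le C$ by \eqref{eq:quiet}. Before it, $|\delta M|\le e^{C\kappa}/Z$ by \eqref{eq:strips}, \eqref{eq:strip} and Lemma \ref{lem:shear}(i). For $t\le t_{j-1}$, on the vorticity coming from $\bar\Omega$ we have $|Ay|\ge cZ|A|/|P|$. This vorticity therefore contributes at most $C|P|^2Z^{-2}$ to $\nabla U(t,0)$. The first wave contributes negligibly: on its cap by Lemma \ref{lem:shear}(iv), since its profile vanishes near $0$, and elsewhere because of its amplitude. The second shear has a negligible effect by Lemma \ref{lem:shear}(i). Only the waves can be nonzero at the origin. This proves (i).

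For (ii), apply Lemma \ref{lem:thin} to the boundedly many legs between $s_1^-$ and $t_j$. The size is at most $e^{Cb}$ at $s_1^-$ and at most $e^{Cb_j}$ at $s_2^-$, and the radii of the waves are at most $e^{3L}$.
\end{proof}

\subsection{Raising the strain and reversing it}

We need two kinds of pattern $f$. The first is a piece of the Bahouri--Chemin cross, bent so as to follow the flow.

\begin{lemma}\label{lem:amp}
Let $M$ be hyperbolic on $[t_j,t'']$, with $\re m\ge2\sigma$ and $|\nu|\le1$. Let $I=[t_a,t_b]\subset[t_j,t'']$ satisfy $\int_{t_j}^{t_b}|M|\le\ell$, and suppose $|\arg m|\le\alpha'$ on $I$. Let $\lambda$ be the growth exponent on $I$, with $\lambda(t_a)=0$ and $\lambda(t_b)=\lambda_b$, and let $C\kappa\le q\le\lambda_b/10$. Then there is $f$ as in Lemma \ref{lem:key}, with $t'=t_b$, such that on $[t_j,t'']$
\[
\delta m^*=\frac\ve\pi\,1_I\,\min\{q,2\lambda,2(\lambda_b-\lambda)\}\,\zeta(t)+O(\ve\kappa).
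\]
Here $\zeta(t)$ lies in the convex hull of $\{e^{i\theta}:|\theta|\le\alpha'\}$.
\end{lemma}

\begin{proof}
Use the frame on $I$ whose first axis is horizontal at $t_a$ and whose second axis is vertical at $t_b$. By the equation for the angle, these axes deviate from the coordinate axes by angles $\theta_u,\theta_s$ of size at most $\alpha'/2+C/\sigma$.

We want a particle to carry the vorticity $\ve$ when its trajectory satisfies
\[
\lambda_b\le\ln x_1(t_b)\le\lambda_b+q,\qquad q+C\kappa\le\ln x_2(t_a)\le2\lambda_b-C\kappa,
\]
with continuous cutoffs of unit width in these logarithms, and with the even reflection added. Such a particle is in $\Cs_{1/2}$ at time $t_a$ and in $\Cu_{1/2}$ at time $t_b$. Otherwise, growth in the cones would violate one of the two conditions.

Given an even vorticity at time $t_a$, with values in $[0,\ve]$ and radius at most $e^{3\ell}$, this rule and its flow define a new vorticity of the same kind. The map is continuous for the weak-$*$ topology, so Schauder's theorem gives a fixed point. Let $f$ be the value of this solution at time $t_j$.

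Consider a particle with $|x_1|,|x_2|\ge\theta_0|x|$ at a time $t\in I$, where $\theta_0=C\kappa/\sigma$. The ratio $|x_2/x_1|$ decays exponentially, at a rate at least $\sigma$, until it is $O(1)$. Integrating $\dot x_1/x_1=\lambda'+O(\kappa|x|/|x_1|)$ gives $x_1(t_b)=x_1e^{\lambda_b-\lambda+O(\kappa)}$. In the same way, $x_2(t_a)=x_2e^{\lambda+O(\kappa)}$.

So on each ray outside the sectors of angle $\theta_0$ around the axes, $\omega^*/\ve$ agrees with the indicator of
\[
\pm\big([e^\lambda,e^{\lambda+q}]\times[e^{q-\lambda},e^{2\lambda_b-\lambda}]\big),
\]
except on a set of logarithmic length $O(\kappa)$. The sectors contribute $O(\ve\theta_0\ell)=O(\ve\kappa)$ to \eqref{eq:output}. The ray of angle $\theta$ meets the rectangle in logarithmic length $\min\{q,2\lambda,2(\lambda_b-\lambda)\}+O(1+|\ln\sin2\theta|)$. The integral of $\Psi$ over the angles between the two axes is $(e^{2i\theta_u}+e^{2i\theta_s})/2$. This proves the formula on $I$.

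The same computation gives $\int|\omega^*||x|^{-2}\le C\ve\kappa$ at the times $t_a$ and $t_b$. Outside $I$ the particles recede from the origin, so this bound persists.
\end{proof}

The second kind of pattern is a sector, which produces a short pulse of strain. For an arc of directions $\Gamma$, put
\[
\mathcal V_\Gamma(m)(t)=\int_\Gamma\Psi(A(t)e^{i\theta})\,d\theta,
\]
where $A$ is generated by $m$ with $\nu=0$ and $A(0)=I$. We consider the control system
\begin{equation}\label{eq:control}
\pr_sm=a(s)\,\mathcal V_{\Gamma(s)}(m),
\end{equation}
with piecewise constant real $a(s)$ and arcs $\Gamma(s)$.

We call $m$ \emph{embedded} if it never vanishes and $A(t,t')$ is never a rotation for $t\ne t'$. Equivalently, $t\mapsto A^TA$ is a regular simple curve in the hyperbolic plane. On a compact interval this is an open condition in the uniform norm.

\begin{lemma}\label{lem:steer}
The following families $m_s$ can be followed, with arbitrarily small uniform error, by solutions of \eqref{eq:control}, after reparametrizing $s$.
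\begin{enumerate}
\item[(i)] Any continuous family of embedded functions on a compact interval. The arcs can be chosen to avoid two given directions that depend continuously on $m$.
\item[(ii)] Any continuous family of positive functions in $1+C_0(\R)$. The arcs can be chosen to avoid the axes.
\end{enumerate}
\end{lemma}

\begin{proof}
We first show that the real span of the $\mathcal V_\Gamma(m)$ is dense at each $m$ of the given type.

In case (i), regard $Ae_1$ and $Ae_2$ as complex numbers, and let $z(t)=Ae_2/Ae_1$. This is a simple arc in the upper half-plane. Up to conjugation and a fixed nonvanishing factor, the closed span contains the functions $(z(t)+a)^{-2}$ for $a$ in a real interval. Suppose that a complex measure $\mu$ on the arc satisfies $\re\int(z+a)^{-2}d\mu=0$ for these $a$. Then
\[
\int(z+a)^{-2}d\mu+\int(\bar z+a)^{-2}d\bar\mu
\]
vanishes for all complex $a$ outside two disjoint arcs, one in each half-plane. So the first term extends to an entire function that vanishes at infinity, and it is zero. Hence $\mu$ annihilates all polynomials. By Walsh's theorem \cite{W}, polynomials are dense in the continuous functions on a Jordan arc. Thus $\mu=0$.

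In case (ii), subtracting the field of the reflected arc gives $2\re\mathcal V_\Gamma$. The closed span of these real fields contains every function $\mathrm{sech}^2(2\lambda(t)-a)$, $a\in\R$, where $\lambda'=m$. These span a dense subspace of $C_0(\R)$, because the Fourier transform of $\mathrm{sech}^2$ has no zeros.

In both cases the fields are locally Lipschitz in the uniform norm, also for complex perturbations of $m$. In case (ii) this holds because they decay exponentially in $t$.

We may assume that the family is piecewise linear. Density holds on a neighbourhood of it, taken among real functions in case (ii). A locally finite partition of unity then gives a locally Lipschitz field, locally a finite combination of the $\mathcal V_\Gamma$, which is uniformly as close to $\pr_sm_s$ as we wish. Its trajectory follows the family. Being compact, this trajectory involves only finitely many arcs. Rapid switching between these arcs approximates it by a solution of \eqref{eq:control}.
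\end{proof}

\begin{lemma}\label{lem:flip}
There is a solution $m_s$, $0\le s\le s_1$, of \eqref{eq:control} on $\R$ with $m_0=1$, and there is $s_0<s_1$, such that the following holds for all sufficiently large $T_*$.
\begin{enumerate}
\item[(i)] For every $s$, $|m_s-1|\le10^{-3}$ on $|t|\ge T_*$. The arc $\Gamma(s)$ is mapped into $\Cu_{1/2}$ by $A_s(T_*)$, and into $\Cs_{1/2}$ by $A_s(-T_*)$. Its images have norm at least $e^{T_*/2}$.
\item[(ii)] The matrix $A_s(T_*,-T_*)$ maps the half-cone $\{|x_2|\le x_1/10\}$ into $\{|x_2|<x_1\}$ for $s=s_0$, and into $\{|x_2|<-x_1\}$ for $s=s_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
On $[0,1]$ consider $m=ke^{2i\theta t}$, with $k\ge1$ and $0\le\theta\le5\pi/6$. Then $A(t)=e^{i\theta t}\exp(tN)$, where $Nx=k\bar x-i\theta x$ and $N^2=k^2-\theta^2$. Since $\theta<\pi$, the matrix $\exp(tN)$ is not a rotation for $0<t\le1$. So all these functions are embedded. For $\theta=5\pi/6$ and large $k$, the matrix $A(1)$ sends all directions within $\pi/4$ of $e_1$ close to the direction $5\pi/6$.

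By Lemma \ref{lem:steer}(i), we can steer $m=1$ on $[0,1]$ to a function with this property. We can do so with arcs that avoid the horizontal, and whose images under $A_s(1)$ avoid the vertical. Fix this control.

Let $\Pi$ be large. Let $\tilde m$ equal $1/\Pi$ on $[0,\Pi]$, equal $1$ outside $[-1,\Pi+1]$, and be linear in between. Starting from $\tilde m$, apply the fixed control with $a(s)$ divided by $\Pi$. On $[0,\Pi]$ the solution is just the previous one, rescaled.

Outside $[0,\Pi]$, as long as $|m-\tilde m|\le C/\Pi$, the arcs are kept away from the origin and are expelled exponentially. This holds uniformly in $\Pi$, because they make a fixed angle with the contracting direction. So the fields are bounded there, and $|m-\tilde m|\le C/\Pi$ persists. For large $\Pi$ this gives (i) and (ii) for this part of the control, with $s_0$ its starting point.

Finally, fix $\Pi$, and use Lemma \ref{lem:steer}(ii) to steer $1$ to a sufficiently good approximation of $\tilde m$ during $0\le s\le s_0$.
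\end{proof}

\subsection{The induction}

\begin{prop}\label{prop:step}
Let $2\le j<J$, and suppose that $M$ is $j$-ready. By inserting at most $C\delta^{-4}/\ve$ cells from Lemmas \ref{lem:align} and \ref{lem:key}, we can make it $(j+1)$-ready, with $t_{j+1}=t_j+\delta$.
\end{prop}

\begin{proof}
Every cell from Lemma \ref{lem:key} is followed by one from Lemma \ref{lem:align} with $i=j$. This is allowed by Lemma \ref{lem:key}(ii), and it restores (R3) at $t_j$.

Given the stated number of cells, the errors $O(\ve\kappa)$ add up to $C\delta^{-4}\kappa\ll\alpha\delta\sigma_j$. The changes to $M$ and $B$ on $[0,t_{j-1}]$, and the changes to $\nu$, are summable over all stages and tend to zero as $L_0\to\infty$. Each excursion will satisfy (R1)--(R3) with room to spare when it is created. So these conditions survive all later insertions.

To \emph{raise the rate by $\varsigma$ on $I$}, we apply Lemmas \ref{lem:amp} and \ref{lem:key} a total of $\pi\varsigma/(\ve q)$ times, with $q\approx\alpha\sigma_j\min(|I|,\delta)$. This adds $\varsigma\zeta(t)$ to $m$ on $I$, with $\zeta$ as in Lemma \ref{lem:amp}. The exception is two end intervals of duration $O(\alpha\min(|I|,\delta))$, on which only a fraction is added. Sums of numbers in a sector stay in that sector. So the bound on $|\arg m|$ increases only through the errors just estimated.

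Put $a=\ell/100=\sigma_{j+1}$. A \emph{burst} of length $\Sigma\le C\Lambda$ on $[s,s+\Delta]$ is the following operation. Let $k=\lceil\Sigma/a\rceil$. For $i=0,\dots,k-1$ in this order, raise the rate by $2^i\Sigma/(k\Delta)$ on $[s,s+2^{-i}\Delta]$. This adds $\Sigma(1+O(\alpha))$ to the total length. However, it never adds more than $3a$ to the length of the interval currently being treated. This is how we create a long stroke while keeping the restriction $\int_{t_j}^{t_b}|M|\le\ell$. Note that $k$ is bounded by an absolute constant.

Let $\sigma_F=C_1\Lambda/\delta^2$ and $\sigma_R=C_2\sigma_F$, with $C_1$ and then $C_2$ large. Let $I_F$ be the interval of duration $a/\sigma_F$ ending at $t_{j+1}$. Let $I_R$ be the interval of duration $a/\sigma_R$ starting at the midpoint of $I_F$. Let $[t_R,t_R']$ be the third quarter of $I_R$, and let $t_F$ be the end of the first quarter of $I_F$. Put
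\[
F=F_{j+1}=\{|t-t_F|\le T_*/\sigma_F\}.
\]
We insert four groups of cells. The later an event occurs, the earlier its cells are inserted.

\medskip
\noindent\textbf{Group 1.} Raise the rate by $(G-1)\sigma_j$ on $[t_j,3-t_j]$. This gives (R4) for $j+1$, with room for the remaining errors.

\medskip
\noindent\textbf{Group 2.} Raise the rate by $\sigma_F$ on $I_F$, and then by $\sigma_R$ on $I_R$. Then make a burst on $[t_R,t_R']$, chosen so that the length from $F$ to $t_{j+1}$ is $L_{j+1}-b_{j+1}+O(\alpha\Lambda)$. In Groups 1 and 2 we take $t''=3-t_j$.

\medskip
\noindent\textbf{Group 3.} On $F$ we now have $m=\sigma_F(1+O(\alpha))$. Measure time from $t_F$ in units of $1/\sigma_F$, and follow the control of Lemma \ref{lem:flip} by Euler's method.

For one step, let $\omega^*(t_F)$ equal a constant $\ve'$, with $|\ve'|\le\ve$, on the double sector $\{\pm\varrho e^{i\theta}:e^{-\ell}\le\varrho\le1,\ \theta\in\Gamma(s)\}$. On $F$, its particles differ from those of the linear flow by a relative error $O(\kappa/\sigma_F)$. So by \eqref{eq:output},
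\[
\delta m^*=\frac{\ve'\ell}\pi\,\mathcal V_{\Gamma(s)}+O(\ve\kappa)\quad\mbox{on }F.
\]
With $C\sigma_F/(\ve\ell)$ steps, $m/\sigma_F$ follows $m_s$ on $F$ up to $O(\alpha)+O(\kappa/\ell)$.

Outside $F$, each sector is expelled in its cone, by Lemma \ref{lem:flip}(i). The outputs of all the sectors add up to at most $C\sigma_Fe^{-T_*}$, and this bound decays exponentially in the length measured from $F$. We fix $T_*$ large, before choosing $\alpha$. By induction on the cells, $M$ then stays hyperbolic outside $F$. The value $f=\omega^*(t_j)$ satisfies the assumptions of Lemma \ref{lem:key}, which we apply with $t'=t''=t_R$.

We introduce a parameter $\tau\in[0,1]$. The control is stopped at $s_0+\tau(s_1-s_0)$ by continuously reducing the amplitudes $\ve'$ of the last steps to zero.

\medskip
\noindent\textbf{Group 4.} Make a burst on $[t_j,t_j+\delta/4]$, chosen so that the length from $t_j$ to $F$ is $L_{j+1}-b_j+O(\alpha\Lambda)$. Here $t''$ is the left endpoint of $F$.

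\medskip
In all four groups the restriction $\int_{t_j}^{t'}|M|\le\ell$ holds, and $q\ge c\delta^2\ell\gg\kappa$. The number of cells is at most $C\delta^{-4}/\ve$.

After their time $t''$, we use for now only the bound $C\kappa$ on the output of each cell in Groups 3 and 4. Group 4 has at most $C\delta^{-2}/\ve$ cells, with $C$ independent of $C_1$. Its total output is at most $C\Lambda/\delta^2\le\alpha\sigma_F$. The total output of Group 3 is at most $C\sigma_F\Lambda/\ell\le\alpha\sigma_R$. Therefore every intermediate matrix $M$ is hyperbolic on $[t_j,t_R']\setminus F$. The lengths are as stated, up to $O(\alpha\Lambda)$, and Lemma \ref{lem:flip}(ii) remains valid on $F$.

\medskip
\noindent\textbf{Choice of $\tau$.} For the moment we consider the construction only on $[0,t_R']$. Write $b=b_{j+1}$, and consider the final matrix $A$. Let $y$ be the unit vector most expanded by $A$ at the left endpoint of $F$, with the sign chosen so that its image points to the right. Let $\Xi$ be the first component of $A(t_R')y$. By Lemma \ref{lem:flip}(ii), $\Xi>e^{3b}$ if $\tau=0$, and $\Xi<0$ if $\tau=1$. We claim that the construction can be carried out with $\Xi=e^{3b}$.

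Fix the numbers of cells, their scales and the endpoints of the caps in advance. All remaining choices are then continuous functions of $\tau$ and of the fixed points chosen in Lemma \ref{lem:amp} and in Step 4 of Lemma \ref{lem:key}. Each of these fixed points lies in a fixed metrizable compact convex set. Its defining map depends continuously on the earlier unknowns, and is defined on the closed set where those solve their own equations.

Extend these maps, and $\Xi$, to the whole product by Dugundji's theorem \cite{D}: a continuous map from a closed subset of a metric space to a convex subset of a locally convex space has a continuous extension with values in that convex set. Add the map that sends $\tau$ to the point of $[0,1]$ nearest to $\tau+\Xi-e^{3b}$. Schauder's theorem gives a fixed point of the product. By induction, all the original equations hold there. The signs at the endpoints force $\Xi=e^{3b}$.

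Let $\Sigma=L_{j+1}-b+O(\ell)$ be the length from $F$ to $t_R'$. After $F$, write $A(t)y$ as the sum of a solution that starts horizontal and one that ends vertical. At $t_R'$, the first has norm about $e^{3b}$, and the second has norm at most $e^{b+O(\ell)}$. Also $|A(t_R')y^\perp|\le1$. Hence $d(t_R')=3b+O(1)$. Moreover, at the time $t_\natural$ when the length from $F$ is $\Sigma-b/2$, the long axis is already in $\Cu_{1/10}$.

\medskip
\noindent\textbf{The used cells become harmless.} Number the cells of Groups 3 and 4, including those from Lemma \ref{lem:align}, in the order of insertion. Let $A_n$ and $d_n$ belong to the background of the $n$-th cell. At time $t_j$ each cell has size at most $e^{CL_j}$. From $t_j$ to $t_R'$ there are at most five legs, counting $F$ as one. Lemma \ref{lem:thin} therefore gives
\[
A_{n+1}=A_nB_n,\qquad|B_n|\le e^{CL_j}.
\]
So there is a constant $C_3$, independent of $G$, with two properties. Whenever $d_n\ge C_3L_j$, the long axes of $A_n$ and $A_{n+1}$ differ by at most $e^{-L_j}$. And, by \eqref{eq:quiet}, the output of the $n$-th cell is then at most $C$.

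Let $d_n^F$ be the depth at $F$. Later cells only add length before $F$, up to the errors above. Hence $d_{n'}^F\ge d_n^F-CL_j$ for $n'\ge n$. The lengths after $F$ agree for all $n$ up to $L_j$. There are two cases, with $C_4$ a large constant.

If $d_n^F\ge\Sigma-b/2+C_4L_j$, then $d_{n'}(t_\natural)\ge C_3L_j$ for all $n'\ge n$. The long axis of $A_n(t_\natural)$ is then close to that of the final matrix. So $d_n$ increases from $t_\natural$ on.

Otherwise, since the depth cannot become negative, $d_n$ starts to increase before the length from $F$ reaches $\Sigma-b/2+CL_j$.

In both cases, at time $t_R'$ the depth $d_n$ is increasing and is at least $b/2-CL_j$. This exceeds $C_3L_j$, because $b=\beta GL_j$ and $G$ is large.

Now argue by induction on $n$. The background of the $n$-th cell is hyperbolic on $[t_R',3-t_j]$, so its last leg extends to time $3-t_j$. By Lemma \ref{lem:thin}, the output of this cell is at most $C$ there. Thus the construction is valid on the whole time interval, and (R4) holds for $j+1$. So do (R1) and (R2) for the index $j+1$. Finally $d(t_{j+1})\le4b_{j+1}$, and Lemma \ref{lem:align} with $i=j+1$ gives (R3).
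\end{proof}

\begin{proof}[Proof of the Claim]
We first reach a $2$-ready matrix. Consider a model with $t_1=1/4$ and $t_2=1/2$. Outside the reversals it has $\nu=0$ and real $m$, with the lengths in (R2), and $m=\sigma_2$ after $t_2$. Each of its two reversals is an instantaneous rotation by an angle close to $\pi/2$. By continuity, we can choose the angles so that the long axis is diagonal at $t_1$ and at $t_2$.

The curve $A^TA$ consists of three geodesic segments in the hyperbolic plane. Consecutive segments meet only at their common endpoint. The first has depth at most $L_1$, and the third has depth at least $b_2-C>L_1$. So the curve is simple. Round its two corners, in a very short time, to obtain a smooth regular simple curve. The corresponding model is $2$-ready, with room to spare.

The matrix along the trajectory of $x_0$ has $\nu=0$. It is embedded, because hyperbolicity makes some vector grow strictly. Any two regular simple curves from the same point can be joined through such curves, by shrinking each to an initial piece. A curve determines a unique $m$ with $\nu=0$. By Lemma \ref{lem:steer}(i), the system \eqref{eq:control} steers our $m$ arbitrarily close to the one which traces the model curve. In suitable rotating coordinates, the result is $2$-ready.

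This control is realized by cells. Let $f$ be a smoothed double sector in an annulus, together with a distant bump that makes it even and of mean zero. The cell with datum $\ve'f$ has output $\frac{\ve'}{2\pi}\int\Psi(Ax)f\,dx+O(\ve'^2)$. The integral approximates a multiple of $\mathcal V_\Gamma$ as well as we wish. So $O(1/\ve')$ insertions follow the control by Euler's method. Their supports are disjoint, so their total squared $H^1$ norm is $O(\ve')$. We take $\ve'$ small. Starting with a large $N$ puts this and all later insertions inside $B_{x_0}(\vartheta)$.

After this step, let $Q_0$ bound both $|\nabla u|$ and $N$. It depends on $L_0$ but not on $J$. Apply Proposition \ref{prop:step} for $j=2,\dots,J-1$. Note that $t_J\le1/2+\sum\delta_j<1$.

Stage $j$ has $n_j\le C\delta_j^{-10}/T$ cells, and it increases $\|\nabla u\|_{L^\infty}$ by at most $C\delta_j^{-4}L_j$. Since $\delta_j/\delta_i\le(1+|j-i|)^2$, Lemma \ref{lem:insert} applies throughout stage $j$ with $Q=Q_0+C\delta_j^{-4}L_j$. Hence, at the end,
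\[
N\le Q_0+\frac CT\sum_{j<J}\delta_j^{-10}\big(Q_0+\delta_j^{-4}L_j\big)\le\frac{CL_J}T,
\]
provided $J$ is large. The last constant is absolute, because $\delta_j^{-1}\le10(J-j)^2$ and $L_j=G^{j-J}L_J$.

By Lemma \ref{lem:key}(iii), the main parts of the initial data lie in disjoint annuli and are bounded by $\ve_0T$. Dilations preserve $\|\nabla\cdot\|_{L^2}$, so the squared norms of their gradients add up to at most
\[
C\sum_jn_j(\ve_0T\delta_j^6)^2\|\nabla\chi_\rho\|_{L^2}^2\le C/|\ln\rho| .
\]
The other parts add up to at most $C\sum_jn_je^{-L_{j-1}/5}$ in $L^\infty\cap H^1$. Taking $\rho$ small and $L_0$ large gives the required bounds on $g$.

Finally, insert one more cell with datum $L_J^{-2}\chi_1$. Here $\chi_1$ is a fixed smooth even function of mean zero, supported in $1<|x|<2$ and equal to $1$ on some disc. Its scale $r$ satisfies $L_J\le|\ln r|\le CL_J/T$. The displacement bound at the start of the proof of Lemma \ref{lem:thin} holds for any $A$. It shows that $\Omega$ stays supported in $B_0(3)$.

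For $1\le t\le2$ we have $d(t)\ge b_J/2$, by (R3) and (R4). So this cell lies in a strip of width $6e^{-b_J/2}$, and a translation by $7e^{-b_J/2}$ across the strip moves its support off itself. The last estimate of Lemma \ref{lem:insert} now gives \eqref{eq:goal}, with $|v|\le7re^{-b_J/2}\le r^{1+cT}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:growth}]
Let $\bar\omega_0\not\equiv0$ be smooth, odd in each variable, and nonnegative on $[0,1]^2$. Take it supported in $B_0(\epsilon)\setminus\{0\}$, with norm less than $\min(1,\epsilon/2)$ in $L^\infty$ and in $H^1$. The symmetry and the sign persist. The stream function is negative in $(0,1)^2$, and it is harmonic near the origin. Hence its mixed second derivative at the origin is negative. This means that the velocity gradient there has $\nu=0$ and $m>0$, for all times.

Apply the Claim with $x_0=0$ and small $\vartheta$. By \eqref{eq:goal},
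\[
\|\nabla\omega(t)\|_{L^p}\ge|v|^{-1}\|\omega(t,\cdot+v)-\omega(t)\|_{L^p}\ge c\,r^{2/p-1-cT}|\ln r|^{-3}.
\]
For $p=2-c'T$ with $c'$ small, the right side tends to infinity as $\vartheta\to0$.
\end{proof}

\section{Proof of Theorem \ref{thm:loss}}

We apply the Claim infinitely often, at different points. Start from the datum $\bar\omega_0$ of the last proof. Choose distinct nonzero points $x_k\to0$ in a disc around the origin on which it vanishes. If they are close enough to the origin, then along their trajectories, for $0\le t\le3/2$, the velocity gradient is hyperbolic with a uniform margin. Let $T_k$ be a sequence in which each of the numbers $2^{-n}$, $n\ge1$, occurs infinitely often.

\begin{proof}[Proof of Theorem \ref{thm:loss}]
Put $\omega^{(0)}=\bar\omega$. Given $\omega^{(k-1)}$, apply the Claim with $x_k$, $T_k$ and a small $\vartheta_k$. We obtain $g_k$, $r_k$, and the solution $\omega^{(k)}$ with datum $\omega_0^{(k-1)}+g_k$. We take the discs $B_{x_k}(\vartheta_k)$ pairwise disjoint, contained in $B_0(\epsilon)$, and disjoint from $\supp\bar\omega_0$. Then all the data are bounded by $1$.

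As $\vartheta_k\to0$, the solution $\omega^{(k)}$ converges to $\omega^{(k-1)}$ in $C([0,3/2];L^2)$, and the flows converge uniformly. Consider the trajectories starting from the compact set $\{0\}\cup\{x_i:i>k\}$. Both vorticities vanish in a neighbourhood of these trajectories that does not depend on $\vartheta_k$. The velocities are harmonic there, so their gradients converge uniformly along the trajectories. For $\vartheta_k$ small enough, we therefore lose only a fraction $2^{-k-1}$ of the margin of hyperbolicity, and the induction continues.

We also require $\vartheta_k<2^{-k-1}\epsilon$, and
\[
\sup_{0\le t\le1}\|\omega^{(k)}(t)-\omega^{(k-1)}(t)\|_{L^2}\le2^{-k}\min_{i<k}r_i^2 .
\]
The datum $\omega_0=\bar\omega_0+\sum_kg_k$ then has all the properties listed in the theorem. Its solution $\omega$ is the limit of the $\omega^{(k)}$, and $\|\omega(t)-\omega^{(k)}(t)\|_{L^2}\le r_k^2$.

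Fix $0<t\le1$, and choose $T=2^{-n}$ with $T\le t\le2T$. Let $k$ be large, with $T_k=T$, and let $v$ be the vector given by \eqref{eq:goal} for $\omega^{(k)}$. By Chebyshev's inequality, \eqref{eq:goal} also holds for $\omega$, with both lower bounds halved. If $\omega(t)\in W^{s,p}$ with $0<s\le1$, it follows that
\[
c\,r_k^{2/p}|\ln r_k|^{-3}\le\|\omega(t,\cdot+v)-\omega(t)\|_{L^p}\le C_{s,p}\|\omega(t)\|_{W^{s,p}}\,r_k^{s(1+cT)}.
\]
Letting $k\to\infty$ along these indices gives $sp(1+ct/2)\le2$. This is impossible if $sp\ge2-c't$ with $c'$ small.
\end{proof}

\begin{rem}
The function $\chi_\rho$ has height one and arbitrarily small $H^1$ norm. This is what keeps $c$ fixed while the norms of the $g_k$ tend to zero. It is also the reason why $\omega_0$ is discontinuous at the origin, as \cite{BN} requires.
\end{rem}

\section{Open Problems}

We close with three questions that our argument leaves open.

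\subsection{Problem 1: Smaller Critical Spaces}

The data of \cite{BL,EJ} may be taken in certain spaces $W^{2/p,p}$ with $p<2$, which are smaller than $H^1$. We have treated only data in $H^1$. The waves of Lemma \ref{lem:shear} have amplitude about $e^{-2L}$ on a set of area about $e^{2L}$. This suggests that continuous loss occurs for every $p>1$. It cannot occur for $p=1$, where regularity persists \cite{DJ}.

\subsection{Problem 2: Large Times}

Theorem \ref{thm:loss} shows that \eqref{eq:losing} has the correct order for small times. It does not decide whether a solution with $L^\infty\cap H^1$ data can leave $W^{1,p}$ for every $p>1$ in finite time, a possibility raised in \cite{EJ}.

\subsection{Problem 3: Generic Data}

The Claim applies to any smooth solution with a hyperbolic trajectory outside the support of the vorticity. If the assumption of hyperbolicity could be removed, Baire's theorem would give continuous loss for generic $H^1$ data in the unit ball of $L^\infty$.

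\end{document}
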